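\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\pf}{\noindent Proof. \quad}
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\bf\large Exact distribution of the current for the flat asymmetric exclusion
process and six vertex model with a parameter}

\vspace{5mm}
\begin{quote}\small
The asymmetric simple exclusion process is called flat when it starts with
every second site occupied. The Pfaffian formula known for this case evaluates
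a generating function which does not in general determine the law of the
current, and its asymptotic analysis has remained formal. We obtain the law
itself, for every time and every asymmetry, as an absolutely convergent series
of contour integrals. After an explicit independent shift of the current the
series is a Fredholm Pfaffian. We embed the flat state in a family with a
parameter which distinguishes odd from even sites, resembling the parameter in
the orthogonal matrix ensembles of Forrester and Rains. In the underlying stochastic
six vertex model this parameter can be exchanged for an additional line. The
exchange leads to a Pfaffian formula for the finite system, whose skew kernel
is then inverted explicitly. As an application we prove a local limit theorem
for the current, and convergence to the GOE Tracy--Widom law at the optimal
rate $t^{-1/3}$.
\end{quote}

\section{Introduction}

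In the asymmetric simple exclusion process (ASEP), particles on $\mathbb Z$
jump to the right at rate $1$ and to the left at rate $q$, with jumps onto
occupied sites suppressed. Throughout, $0<q<1$. Let $J_t$ be the net number of
particles which have passed from site $0$ to site $1$ by time $t$. For the step
initial condition, Tracy and Widom \cite{TW09} used a Fredholm determinant
formula to show that $J_t$ has the fluctuations of the largest GUE eigenvalue.
The other basic deterministic initial condition is the flat one, in which every
second site is occupied. For $q=0$ this too is solved exactly, and the
fluctuations are those of the largest GOE eigenvalue \cite{Sa05,BFPS07}.

The flat problem with $q>0$ has proved harder. Lee \cite{Le10} found a contour
integral formula for the distribution, but not in a form suited to asymptotics.
Guided by the replica calculation of Calabrese and Le Doussal \cite{CL11} for
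the KPZ equation, Ortmann, Quastel and Remenik \cite{OQR17} proved a Fredholm
Pfaffian formula for
\begin{equation}\label{oqr}
\mathbb E\big[\exp_q(zq^{J_t})\big],
\end{equation}
where $\exp_q$ is the symmetric $q$-exponential. They point out
\cite[Remark 2.2]{OQR17} that (\ref{oqr}) does not in general determine the
distribution. Moreover $\exp_q$ oscillates with growing amplitude on the
negative axis, and for this reason their passage to the GOE limit is formal.
The limit law has since been established by other methods \cite{QS23,ACH24},
which give neither a finite time formula nor a rate. Exact formulas have been
analysed for the half-flat initial condition \cite{DM24} and for the half line
\cite{BBCW18,He24}. To our knowledge, no formula for flat ASEP has been
available which both determines the law and admits a rigorous asymptotic
analysis. Our purpose is to provide one.

The approach has a parallel in the work of Forrester and Rains \cite{FR04} on
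orthogonal matrix ensembles. They regard the Laguerre orthogonal ensemble as the
member $A=0$ of the family of densities proportional to
\begin{equation}\label{loe}
\prod_{j=1}^{2n}e^{-x_j/2}\prod_{j=1}^ne^{A(x_{2j-1}-x_{2j})/2}
\prod_{j<k}(x_j-x_k),\qquad x_1>\cdots>x_{2n}>0 .
\end{equation}
The parameter weights the odd and even labelled coordinates differently, in such
a way that its effect is known exactly once every second coordinate is
integrated out. They then compute the Pfaffian correlations of the whole family
by inverting a skew matrix explicitly. The density (\ref{loe}) is a limit of the
measure of Baik and Rains \cite{BR01} on partitions,
\begin{equation}\label{br}
\Prob(\lambda)\propto a^{\lambda_1-\lambda_2+\lambda_3-\cdots}\,
s_\lambda(x_1,\dots,x_N),
\end{equation}
and here the mechanism is the Pieri rule. For the odd labelled parts of
$\lambda$, having parameter $a$ is the same as having parameter $0$ and one
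extra variable $x_{N+1}=a$.

A similar structure is present in ASEP. Suppose that initially each block
$\{2i-1,2i\}$ contains exactly one particle, which independently of the other
blocks is on the odd site with probability $p\in[0,1]$. Put
\begin{equation}\label{ap}
a=q+(1-q)p .
\end{equation}
The cases $p=0$ and $p=1$ are the two flat states. We will see that in the six
vertex model which discretizes this process, having parameter $a$ is the same as
having parameter $qa$ and one extra line with spectral variable $a$.

To state the outcome, write $(u;q)_n=\prod_{j=0}^{n-1}(1-uq^j)$ and
\[
\theta(u)=(u;q)_\infty(q/u;q)_\infty,\qquad
\eta(z)=\frac{(q;q)_\infty}{(z^{-2};q)_\infty}.
\]
Fix $q^{1/2}<r<1$. For a continuous function $G$ on the circle $|z|=r$ define
\begin{equation}\label{Lam}
\Lambda[G]=\sum_{k=0}^\infty\frac1{k!}\oint\cdots\oint
\prod_{i=1}^kG(z_i)\eta(z_i)\frac{dz_i}{2\pi iz_i}
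\prod_{1\le i<j\le k}\frac{z_i-z_j}{1-z_iz_j}\,
\frac{z_i\theta(z_j/z_i)}{\theta(z_iz_j)},
\end{equation}
with all integrals over that circle. The series converges absolutely. Let $\chi$
be independent of the process, with
\[
\Prob(\chi=l)=(q;q)_\infty\frac{q^l}{(q;q)_l},\qquad l=0,1,\dots .
\]
Our main result, Theorem \ref{main}, is that for all $t\ge0$ and
$n\in\mathbb Z$
\begin{equation}\label{m1}
\Prob(\chi-J_t\le n)=\Lambda[z^{2n}G_t],\qquad
G_t(z)=\frac{(a/z;q)_\infty}{(az;q)_\infty}
\exp\Big(-(1-q)t\,\frac{1+z}{1-z}\Big).
\end{equation}
The shift by $\chi$ can be undone, giving
\begin{equation}\label{m2}
\Prob(J_t\ge j)=\sum_{l=0}^\infty d_l\,\Lambda[z^{-2j-2l}G_t],\qquad
d_l=\frac{(-1)^lq^{l(l+1)/2}}{(q;q)_l(q;q)_\infty}.
\end{equation}
A further shift by a discrete Gaussian turns (\ref{m1}) into a Fredholm
Pfaffian. The formula is well suited to asymptotics. With $T=(1-q)t$ and
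$j=(T-sT^{1/3})/4$ an integer, we show in Corollary \ref{goe} that
\begin{equation}\label{m3}
\Prob(J_t\ge j)=F_{\rm GOE}(s)+O(T^{-1/3}),\qquad
\Prob(J_t=j)=4T^{-1/3}F_{\rm GOE}'(s)+O(T^{-2/3}),
\end{equation}
uniformly for bounded $s$, where $F_{\rm GOE}$ is the GOE Tracy--Widom
distribution function.

Several ingredients are borrowed. Using a solution of the reflection
equation \cite{Sk88} as an initial state goes back to \cite{GZ94}, and was
applied to the N\'eel state of the XXZ chain in \cite{Po14}. Evaluating a
triangular partition function by interpolation is the Izergin--Korepin method,
in the Pfaffian form of \cite{Ku02,BWZ15}. The two random shifts, and kernels
built from theta functions, are familiar from the periodic and free boundary
Schur measures \cite{Bo07,BBNV18} and from their use in half space problems
\cite{IMS22,He24}.

Section 2 defines the six vertex model and proves the exchange relation for the
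parameter. In Section 3 this is used to evaluate certain averages as finite
Pfaffians. Section 4 inverts the skew kernel and converts the Pfaffian into the
series (\ref{Lam}). The limits giving (\ref{m1}) and (\ref{m3}) are taken in
Section 5, and Section 6 compares our formulas with earlier ones.

\section{The flat six vertex model with a parameter}

\subsection{Definition}
Consider $2N$ sites, each with basis states $\ket0$ and $\ket1$. The stochastic
six vertex matrix \cite{BCG16} $R_i(z)$ acts on sites $i,i+1$. It fixes
$\ket{00}$ and $\ket{11}$, and with $b=b(z)=(1-z)/(1-qz)$ it maps
\[
\ket{10}\mapsto(1-b)\ket{10}+b\ket{01},\qquad
\ket{01}\mapsto qb\ket{10}+(1-qb)\ket{01}.
\]
It satisfies $R_i(1)=1$, $R_i(z)R_i(1/z)=1$ and the Yang--Baxter equation
\[
R_i(u)R_{i+1}(uv)R_i(v)=R_{i+1}(v)R_i(uv)R_{i+1}(u).
\]
Let each site carry a spectral label. To \emph{cross} adjacent labels $u$ (on
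the left) and $v$ means to apply $R_i(u/v)$ and interchange the labels. By the
above relations, the operator produced by a sequence of crossings depends only
on the resulting permutation of the labels.

The parameter enters through the two site state
\begin{equation}\label{psi}
\psi^a(x)=\bar g(x)\ket{10}+g(x)\ket{01},\qquad
g(x)=\frac{1-ax}{1-qx^2},\quad \bar g(x)=1-g(x)=\frac{x(a-qx)}{1-qx^2},
\end{equation}
which carries the labels $(1/x,x)$. A superscript showing the value of the
parameter will be attached to other symbols when needed. Start from
$\psi^a(x_1)\otimes\cdots\otimes\psi^a(x_N)$, and cross $x_i$ with $1/x_j$ for
all $i<j$, so that the labels end in the order
\[
(1/x_1,\dots,1/x_N,x_1,\dots,x_N).
\]
Let $h$ be the number of particles on the first $N$ sites at the end, and let
$\langle\varphi(h)\rangle_N$ be the average of a function of $h$ with respect to
the resulting weights. The weights sum to one. They are probabilities when
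$0<x_i<1$ and $qx_i\le a\le1/x_i$, and in general we regard the averages as
rational functions of $a,x_1,\dots,x_N$.

Crossings within one half of the system preserve both the total weight and the
value of $h$. Hence the averages may be computed from any sequence of crossings
which brings the labels $1/x_j$, in whatever order, to the first $N$ sites.

\subsection{Exchange relations}

\begin{lemma}\label{exch}
We have
\begin{align}
R_1(y/x)R_2(xy)\,\psi^a(x)\otimes\psi^a(y)
&=R_3(y/x)R_2(xy)\,\psi^a(y)\otimes\psi^a(x),\label{re}\\
R_2(a/x)R_1(ax)\,\ket1\otimes\psi^{qa}(x)&=\psi^a(x)\otimes\ket1 .\label{tr}
\end{align}
\end{lemma}

\pf In (\ref{re}) the coefficients of $\ket{1100}$, $\ket{0011}$, $\ket{1010}$
and $\ket{0101}$ agree whatever the function $g$. Put $\alpha=\bar g/g$,
$b=b(xy)$ and $c=b(y/x)$. The coefficients of $\ket{1001}$, and those of
$\ket{0110}$, agree if
\[
\alpha(y)(1-qc)+\alpha(x)\alpha(y)(1-qb)c=\alpha(x)(1-c)+(1-b)qc .
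\]
With $\alpha(x)=x\gamma(x)$ this reads
\[
(1-qxy)\big(\gamma(y)-\gamma(x)\big)=(x-y)\big(q-\gamma(x)\gamma(y)\big).
\]
For $\gamma(x)=(a-qx)/(1-ax)$, both sides equal
$(q-a^2)(x-y)(1-qxy)/((1-ax)(1-ay))$.

For (\ref{tr}), multiply through by $1-qx^2$. After $R_1(ax)$ has acted, the
state is
\[
qx(a-x)\ket{110}+(1-q)ax\ket{101}+(1-ax)\ket{011}.
\]
Since $b(a/x)=(x-a)/(x-qa)$, the action of $R_2(a/x)$ makes the coefficient of
$\ket{110}$ vanish. Conservation of weight then makes the coefficient of
$\ket{101}$ equal to $x(a-qx)$. \epf

\begin{prop}\label{spec}
The average $\langle\varphi(h)\rangle_N$ is symmetric in $x_1,\dots,x_N$. Its
product with $\prod_{i\le j}(1-qx_ix_j)$ is a polynomial of degree at most $N+1$
in each $x_i$. Furthermore
\begin{align}
\langle\varphi(h)\rangle_N\big|_{x_{N-1}x_N=1}&=\langle\varphi(h+1)\rangle_{N-2},
\label{s1}\\
\langle\varphi(h)\rangle_N\big|_{x_N=0}&=\langle\varphi(h)\rangle_{N-1},\qquad
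\langle\varphi(h)\rangle_N\big|_{x_N=\infty}=\langle\varphi(h+1)\rangle_{N-1},
\label{s2}\\
\langle\varphi(h)\rangle^{qa}_N\big|_{x_N=a}&=\langle\varphi(h)\rangle^a_{N-1}.
\label{s3}
\end{align}
\end{prop}

\pf According to (\ref{re}), four crossings carry $\psi(x)\otimes\psi(y)$ to
$\psi(y)\otimes\psi(x)$, labels included. This gives the symmetry. The degree
bound holds because $x_i$ occurs in one state $\psi$ and in $N-1$ matrices $R$.
By the symmetry we may specialize whichever variables are convenient.

If $x_1x_2=1$, the crossing of $x_1$ with $1/x_2$ is the identity. The first two
sites then take no further part, and they hold exactly one particle. Sites $3$
and $4$ are in the state $\psi(x_2)$ with labels $(x_1,x_2)=(1/x_2,x_2)$, both
destined for the right half. Move this pair to the far right by (\ref{re}). What
remains is the system with variables $x_3,\dots,x_N$, which proves (\ref{s1}).

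If $x_1=0$ then $\psi(x_1)=\ket{01}$ and $b=1$ in each of its crossings, so its
particle travels to the right half without disturbing the others. If
$x_N=\infty$ then $\psi(x_N)=\ket{10}$ and $qb=1$, so its particle travels
freely to the left half. This proves (\ref{s2}).

Finally $\psi^{qa}(a)=\ket{01}$. Take $x_1=a$, and move the occupied site with
label $a$ to the far right. By (\ref{tr}), each $\psi^{qa}(x_j)$ that it passes
becomes $\psi^a(x_j)$. This proves (\ref{s3}). \epf

Relation (\ref{s3}) is the $q$-analogue of the property of (\ref{br}) recalled
in the Introduction.

\section{Pfaffian formula for the finite system}

Let $F:\mathbb Z\to\mathbb C\setminus\{0\}$ be a solution of the recurrence
\begin{equation}\label{rec}
F(n+1)+qF(n-1)=(1+q+\zeta q^{2n+1})F(n).
\end{equation}
Put
\[
u_n=\frac{F(n+1)}{F(n)}-1,\qquad v_n=\frac{F(n-1)}{F(n)}-1,\qquad
c_n=u_n+qv_n=\zeta q^{2n+1}.
\]
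We will evaluate $\cA_N(n)=\langle F(n+\lceil N/2\rceil-h)\rangle_N$. Write
\[
S(x,y)=\frac{x-y}{1-xy},\qquad Q(x,y)=\frac{x-y}{1-qxy}.
\]
For $N=1$ we have
\[
\cA_1(n)=w_n(x_1),\qquad w_n:=F(n+1)g+F(n)\bar g .
\]
For $N=2$ the events $h=0$ and $h=2$ have weights $g(x_1)g(x_2)b(x_1x_2)$ and
$\bar g(x_1)\bar g(x_2)qb(x_1x_2)$. Hence
\begin{equation}\label{A2}
\cA_2(n)=F(n)\frac{W_n(x_1,x_2)}{S(x_1,x_2)},
\end{equation}
where
\begin{equation}\label{W}
W_n(x,y)=S(x,y)+Q(x,y)\big(u_ng(x)g(y)+qv_n\bar g(x)\bar g(y)\big).
\end{equation}
For odd $N$ we will also need
\[
V_n(x,y)=S(x,y)+c_nq^2xy\,Q(x,y)g(x)g(y).
\]
Let $\alpha\wedge\beta$ denote the kernel
$\alpha(x)\beta(y)-\beta(x)\alpha(y)$. Write $M\equiv M'\pmod w$ if
$M-M'=w\wedge\beta$ for some function $\beta$.

\begin{lemma}\label{wedge}
With $\rho(x)=1/S(x,a)$, each of the kernels
\[
\frac{W^a_n(x,y)}{xy},\qquad xy\,W^a_{n+1}(x,y),\qquad
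\rho(x)\rho(y)W_n^{qa}(x,y)
\]
is congruent to $V_n^a$ modulo $w_n^a$.
\end{lemma}

\pf In this proof a prime denotes evaluation at $y$. A direct calculation gives
$Q\,(gg'-\bar g\bar g')=(xg)\wedge1$. Therefore
\begin{equation}\label{W2}
W_n=S+u_n\,(xg)\wedge1+c_nQ\,\bar g\bar g'
=S-qv_n\,(xg)\wedge1+c_nQ\,gg'.
\end{equation}
Note also that $1+u_ng=w_n/F(n)$ and $1+v_{n+1}\bar g=w_n/F(n+1)$.

For the first kernel, we have $S/(xy)=S+1\wedge x^{-1}$ and
$Q\,(\bar g\bar g'/(xy)-q^2xy\,gg')=a\,\bar g\wedge g$. The first form in
(\ref{W2}) thus gives
\[
\frac{W_n}{xy}=V_n+(1+u_ng)\wedge x^{-1}+ac_n\,\bar g\wedge g,
\]
and $\bar g\wedge g=w_n\wedge g/F(n)$.

For the second kernel, we have $xyS=S-x\wedge1$, $qx^2g=ax-\bar g$ and
$c_{n+1}=q^2c_n$. The second form in (\ref{W2}) gives
\[
xy\,W_{n+1}=V_n-x\wedge(1+v_{n+1}\bar g).
\]

For the third kernel, we have $\rho\rho'S=S+1\wedge\rho$,
$\rho\,(xg^{qa}-a)=g^a$ and $\rho\,\bar g^{qa}=-qxg^a$. Since
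$(xg^{qa})\wedge1=(xg^{qa}-a)\wedge1$, the first form in (\ref{W2}) gives
\[
\rho\rho'W_n^{qa}=V_n^a+(1+u_ng^a)\wedge\rho .
\]
This completes the proof. \epf

For $N$ odd, $\Pf[M;w]$ denotes the Pfaffian of the matrix $[M(x_i,x_j)]$
bordered by the last column $[w(x_i)]$. By row and column operations it depends
only on $M$ modulo $w$.

\begin{prop}\label{fin}
For every $N$ and $n$,
\begin{equation}\label{finPf}
\cA_N(n)=\frac1{\prod_{i<j}S(x_i,x_j)}\times
\begin{cases}F(n)\Pf[W_n(x_i,x_j)]_{i,j=1}^N,&N\text{ even},\\
\Pf[V_n;w_n],&N\text{ odd}.\end{cases}
\end{equation}
\end{prop}

\pf Call the right hand side $\cB_N(n)$. Let $\epsilon=0$ for $N$ even and
$\epsilon=1$ for $N$ odd. By Proposition \ref{spec},
\begin{equation}\label{four}
\begin{aligned}
\cA_N(n)|_{x_{N-1}x_N=1}&=\cA_{N-2}(n),&
\cA_N(n)|_{x_N=0}&=\cA_{N-1}(n+\epsilon),\\
\cA_N(n)|_{x_N=\infty}&=\cA_{N-1}(n+\epsilon-1),\quad&
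\cA_N^{qa}(n)|_{x_N=a}&=\cA^a_{N-1}(n+\epsilon).
\end{aligned}
\end{equation}
We check that $\cB_N$, which is clearly symmetric, obeys the same relations.

As $x_{N-1}x_N\to1$, only the terms of the Pfaffian containing the entry
$(N-1,N)$ survive division by $S(x_{N-1},x_N)$. The ratios $W_n/S$ and $V_n/S$
at that entry tend to $1$, and $S(x,y)S(x,1/y)=1$. This gives the first
relation.

Let $N$ be even. For each $i<N$ absorb the factor $1/S(x_i,x_N)$ into row and
column $i$, and absorb $F(n)$ into the last row and column. By (\ref{A2}) the
last column then consists of values of $\cA_2(n)$. For the three remaining
specializations in (\ref{four}), these are the values of $w_n$, $w_{n-1}$ and
$w_n^a$ respectively. The corresponding factors $1/S(x,x_N)$ are $1/x$, $x$ and
$\rho(x)$. The three relations therefore follow from Lemma \ref{wedge}.

Let $N$ be odd. Replace $V_n$ by $xyW_{n+1}$ and put $x_N=0$. Row $N$ then
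vanishes except for the entry $w_n(0)=F(n+1)$, and we obtain $\cB_{N-1}(n+1)$.
Replacing $V_n$ by $W_n/(xy)$ and using $w_n(\infty)=F(n)$ similarly gives
$\cB_{N-1}(n)$ at $x_N=\infty$. For the last relation we use the cases already
proved. With $x=(x_1,\dots,x_{N-1})$,
\[
\cB^{qa}_N(n)(x,a)=\cB^{qa}_{N+1}(n)(x,a,0)=\cB_N^a(n)(x,0)
=\cB^a_{N-1}(n+1)(x).
\]

The product of $\cB_N$ with $\prod_{i\le j}(1-qx_ix_j)$ is a polynomial, because
the Pfaffian is antisymmetric in the $x_i$. Its degree in $x_N$ is at most
$N+1$, because $\cB_N$ is finite at $x_N=\infty$.

Now use induction on $N$, the cases $N=0,1$ being immediate. For generic values
of $a$ and the other variables, $(\cA_N-\cB_N)\prod_{i\le j}(1-qx_ix_j)$ is a
polynomial in $x_N$ of degree at most $N+1$. Its coefficient of $x_N^{N+1}$
vanishes, and it has the $N+1$ zeros $0,\ a/q,\ 1/x_1,\dots,1/x_{N-1}$. It is
therefore zero. \epf

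Without the zero at $x_N=a/q$ the interpolation would be one condition short.
The argument thus needs the whole family, even for a single value of $a$.

\section{Summation formulas}

\subsection{A Fredholm Pfaffian}
Put $\vartheta(u)=\sum_{s\in\mathbb Z}q^{s^2}u^s$. For $\zeta>0$ let $\sigma$ be
independent of $\chi$ and of the process, with
$\Prob(\sigma=s)=q^{s^2}\zeta^s/\vartheta(\zeta)$ for $s\in\mathbb Z$. From now
on
\[
F(n)=F_\zeta(n)=\Prob(\chi+\sigma\le n).
\]
By Euler's summation,
\[
\hat F(y):=\sum_{n\in\mathbb Z}F(n)y^n=
\frac{(q;q)_\infty\,\vartheta(\zeta y)}{(y;q)_\infty\,\vartheta(\zeta)},
\qquad 0<|y|<1 .
\]
Since $\vartheta(q^2u)=\vartheta(u)/(qu)$, we have
$q\zeta y\hat F(q^2y)=(1-y)(1-qy)\hat F(y)$, and this is the recurrence
(\ref{rec}). Thus Proposition \ref{fin} applies. Note that
$F(n)\le\Prob(\sigma\le n)$ decays faster than exponentially as $n\to-\infty$.

Introduce the antisymmetric kernel
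\[
K(z,w)=\frac{z\theta(w/z)}{\theta(zw)}\,
\frac{\vartheta(\zeta/(zw)^2)}{\vartheta(\zeta)}.
\]
For $k$ even, Schur's Pfaffian identity and its elliptic generalization due to
Okada \cite{Ok06} read
\begin{equation}\label{schur}
\Pf[S(z_i,z_j)]=\prod_{i<j}S(z_i,z_j),\qquad
\Pf[K(z_i,z_j)]=\frac{\vartheta(\zeta/(z_1\cdots z_k)^2)}{\vartheta(\zeta)}
\prod_{i<j}\frac{z_i\theta(z_j/z_i)}{\theta(z_iz_j)} .
\end{equation}
The identity of \cite{Ok06} has a factor $\theta(cZ)\theta(c'Z)$, with
$Z=z_1\cdots z_k$, in place of $\vartheta(\zeta/Z^2)$. We have taken $c'=-c$ and
used the triple product formula.

Let $X$ consist of the circle $|z|=r$ together with the point $-1$. Let $\mu$ be
the measure $\eta(z)dz/(2\pi iz)$ on the circle plus a unit atom at $-1$. We set
$S(-1,-1)=K(-1,-1)=0$, and functions $G$ on the circle are given the value $1$
at $-1$. Define
\begin{equation}\label{tau}
\tau_\zeta[G]=\sum_{k\text{ even}}\frac1{k!}\int_{X^k}
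\Pf[S(z_i,z_j)]\,\Pf[K(z_i,z_j)]\prod_{i=1}^kG(z_i)\,d\mu(z_i).
\end{equation}
This is the Fredholm Pfaffian, in the sense of \cite{Ra00}, of the $2\times2$
kernel ${\rm diag}(S,-K)$ with respect to the measure $G\,d\mu$. By Hadamard's
inequality the $k$th term is at most $C^kk^{k/2}/k!$, locally uniformly for
complex $\zeta\ne0$ with $\vartheta(\zeta)\neq0$.

At most one variable in (\ref{tau}) can sit at the atom, and
$S(z,-1)=z\theta(-1/z)/\theta(-z)=1$. It follows from (\ref{schur}) that
$\tau_\zeta[G]$ is the series (\ref{Lam}), odd $k$ included, with the extra
factor $\vartheta(\zeta/Z^2)/\vartheta(\zeta)$ in the integrand. Hence
\begin{equation}\label{avg}
\Lambda[G]=\oint_{|\zeta|=1}\vartheta(\zeta)\,\tau_\zeta[G]\,
\frac{d\zeta}{2\pi i\zeta},
\end{equation}
which also shows that (\ref{Lam}) converges absolutely. The variable $\sigma-n$
has the law of $\sigma$ with $\zeta$ replaced by $\zeta q^{2n}$, and so
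\begin{equation}\label{shift}
\tau_\zeta[z^{2n}G]=\tau_{\zeta q^{2n}}[G],\qquad
F_\zeta(n+l)=F_{\zeta q^{2n}}(l).
\end{equation}

We need a standard form of Wick's theorem (compare \cite{Ra00}).

\begin{lemma}\label{wick}
We have $\tau_\zeta[1]^2=\det(1-SK)$, the operators acting on $(X,\mu)$. Suppose
this is not zero. For $|y|<r$ let $\tilde S(\cdot,y)$ be the unique solution on
$X$ of
\begin{equation}\label{dyson}
\tilde S(x,y)=S(x,y)+\int_X\!\int_XS(x,z)K(z,w)\tilde S(w,y)\,d\mu(z)\,d\mu(w),
\end{equation}
extended to $|x|<r$ by the same equation. Then for $N$ even and $|x_i|<r$,
\begin{equation}\label{wk}
\prod_{i<j}S(x_i,x_j)\;\tau_\zeta\Big[\prod_{i=1}^NS(z,x_i)\Big]
=\tau_\zeta[1]\,\Pf[\tilde S(x_i,x_j)].
\end{equation}
\end{lemma}

\pf By (\ref{schur}), the left side of (\ref{wk}) is the series (\ref{tau}) for
$G=1$, with the Pfaffian of $S$ taken over $z_1,\dots,z_k,x_1,\dots,x_N$.

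Suppose first that $X$ is replaced by a finite set, whose weights we absorb into
$K$. We may assume that it has even size and that $K$ is invertible. The
expansion of the Pfaffian of a sum, together with Jacobi's formula for
complementary minors, identifies the series with
\[
\Pf\big(S-(K^{-1}\oplus0)\big)\big/\Pf(-K^{-1}),
\]
where $S$ is indexed by $X$ followed by $x_1,\dots,x_N$. For $N=0$ the square of
this is $\det(1-SK)$. The Schur complement of the block indexed by $X$ is
$S+SK(1-SK)^{-1}S=\tilde S$, which gives (\ref{wk}). The general case follows by
approximating the integrals by Riemann sums, the series being dominated through
Hadamard's inequality. \epf

\subsection{Inversion of the skew kernel}
The next result identifies the solution of (\ref{dyson}) with the kernel of
Proposition \ref{fin}.

\begin{prop}\label{inv}
Let $a=0$, $\zeta>0$ and $|y|<r$, and put $\phi(w)=W_0(w,y)$. Then
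(\ref{dyson}) is satisfied by
\[
\tilde S(x,y)=\phi(x)\quad(|x|\le r),\qquad
\tilde S(-1,y)=\tfrac12\big(\phi(-1)-\phi(1)\big).
\]
\end{prop}

\pf Observe that $\phi$ is analytic for $|w|\le1/r$. We first write it as the
image of an explicit function under the $q$-difference operator
\[
\cM\kappa(w)=(w^{-1}-w)\kappa(w)-\frac{\zeta qw}{1-qw^2}\,\kappa(qw).
\]
Put $k_n=q^{-n}(F(n+1)-F(n))$. By (\ref{rec}),
$k_n-k_{n-1}=\zeta q^{n+1}F(n)$, and hence
\[
k_{n+1}+qk_{n-1}=(1+q+\zeta q^{2n+2})k_n .
\]
The series
\[
\kappa_0(w)=\frac1{F(0)}\sum_{n\le-1}F(n)w^{2n},\qquad
\kappa_1(w)=\frac1{F(0)}\sum_{n\le-1}k_nw^{2n+1}
\]
converge for all $w\neq0$. The recurrences for $F(n)$ and $k_n$ show that
\[
(1-qw^2)\cM\kappa_0=-w^{-1}+q(1+v_0)w,\qquad
(1-qw^2)\cM\kappa_1=-u_0-q^2v_0w^2 .
\]
Define
\[
\kappa(w)=\frac1{1-wy}+\kappa_0(w)-\frac y{1-qy^2}\,\kappa_1(w).
\]
Substitute $\zeta q=u_0+qv_0$ in $\cM\kappa$. The terms free of $u_0,v_0$ give
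$-S(w,y)$. The coefficient of $u_0$ is $-Q(w,y)g(w)g(y)$, and that of $qv_0$ is
$-Q(w,y)\bar g(w)\bar g(y)$. Also $\kappa_1(q^{1/2})=q^{1/2}$, as the sum
telescopes. Thus
\begin{equation}\label{kap}
\phi=-\cM\kappa,\qquad \kappa(q^{1/2})=\kappa(-q^{1/2}).
\end{equation}

Next fix $z\in X$ and put $e(w)=K(z,w)\eta(w)$. For $z=-1$ this means
$e(w)=-\eta(w)\vartheta(\zeta/w^2)/\vartheta(\zeta)$. From
$\theta(qu)=-\theta(u)/u$ and the functional equation of $\vartheta$,
\[
e(qw)=\frac{\zeta q^2w^2}{(1-q^2w^2)(1-qw^2)}\,e(w).
\]
With $H(w)=(w^{-1}-w)e(w)\kappa(w)$, the first equation in (\ref{kap}) becomes
\begin{equation}\label{tel}
e(w)\phi(w)=H(qw)-H(w).
\end{equation}
Consequently $\oint_{|w|=r}e\phi\,dw/(2\pi iw)$ is minus the sum of the residues
of $H(w)/w$ in $qr<|w|<r$. The poles there are at $\pm q^{1/2}$, at $\pm q$,
and, when $|z|=r$, at $q/z$.

The residues at $\pm q^{1/2}$ cancel. Indeed $K(z,q^{1/2})=K(z,-q^{1/2})$
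because $\theta(q/u)=\theta(u)$, the function $\eta$ is even, $w^{-1}-w$ is odd,
and $\kappa$ takes equal values at the two points by (\ref{kap}).

By (\ref{tel}), the residues at $\pm q$ and $q/z$ equal those of
\[
\big((w^{-1}-w)\kappa(w)+\phi(w)\big)\,e(w)/w
\]
at $\pm1$ and $1/z$. The residue of $\eta(w)/w$ at each of $\pm1$ is $\frac12$.
For $|z|=r$ we have $K(z,1)=-K(z,-1)$, and the residue of $e(w)/w$ at $1/z$ is
$-z/((1-z^2)\eta(z))$. Therefore, for $|z|=r$,
\[
\oint e\phi\,\frac{dw}{2\pi iw}=\tfrac12K(z,-1)\big(\phi(1)-\phi(-1)\big)
+\frac1{\eta(z)}\Big(\frac{z\phi(1/z)}{1-z^2}-\kappa(1/z)\Big),
\]
while for $z=-1$ the integral is $\frac12(\phi(1)+\phi(-1))$. The first term on
the right is cancelled by the contribution of the atom. Thus
$\Psi(z):=\int_XK(z,w)\tilde S(w,y)\,d\mu(w)$ is given by
\[
\eta(z)\Psi(z)=\frac{z\phi(1/z)}{1-z^2}-\kappa(1/z)\quad(|z|=r),\qquad
\Psi(-1)=\tfrac12\big(\phi(1)+\phi(-1)\big).
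\]

It remains to apply $S$. The function $\kappa(1/z)$ differs from $1/(1-y/z)$ by
an entire function vanishing at $z=0$. Hence
\[
\oint S(x,z)\kappa(1/z)\frac{dz}{2\pi iz}=S(x,y),
\]
both for $|x|\le r$ and for $x=-1$. Substituting $z=1/v$ and taking residues
gives
\[
\oint S(x,z)\frac{z\phi(1/z)}{1-z^2}\frac{dz}{2\pi iz}=
\begin{cases}\phi(x)-\frac12(\phi(1)+\phi(-1)),&|x|\le r,\\
\frac12(\phi(-1)-\phi(1)),&x=-1.\end{cases}
\]
The atom adds $\Psi(-1)$ in the first case and nothing in the second. In both
cases $\int_XS(x,z)\Psi(z)\,d\mu(z)=\tilde S(x,y)-S(x,y)$, as required. \epf

\subsection{The distribution of the height}

\begin{thm}\label{six}
Let $|a|,|x_1|,\dots,|x_N|<1/r$, and put
\[
G(z)=\frac{(a/z;q)_\infty}{(az;q)_\infty}\prod_{i=1}^N\frac{1-x_i/z}{1-x_iz}.
\]
For all $n\in\mathbb Z$ and $\zeta>0$,
\begin{equation}\label{sixf}
\big\langle F_\zeta(n-h)\big\rangle_N=\tau_\zeta[z^{2n}G],\qquad
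\big\langle\Prob(\chi\le n-h)\big\rangle_N=\Lambda[z^{2n}G].
\end{equation}
When the weights are probabilities, the left sides are
$\Prob(h+\chi+\sigma\le n)$ and $\Prob(h+\chi\le n)$.
\end{thm}

\pf First let $a=0$, $N$ even and $|x_i|<r$, so that $z^NG=\prod_iS(z,x_i)$.
Write $\zeta=\zeta_0q^{2m}$ with $q^2\le\zeta_0\le1$. Then (\ref{shift}) shows
that $\tau_\zeta[1]\to1$ and $F_\zeta(0)\to1$ as $\zeta\to0^+$. For small
$\zeta$, Lemma \ref{wick} and Propositions \ref{inv} and \ref{fin} combine to
give
\[
\tau_\zeta[z^NG]=\frac{\tau_\zeta[1]}{F_\zeta(0)}\,
\big\langle F_\zeta(N/2-h)\big\rangle_N .
\]
Take $N=2$ and $x_1=x_2=0$, so that $h=0$. By (\ref{shift}), the ratio
$\tau_\zeta[1]/F_\zeta(0)$ is then seen to be unchanged by
$\zeta\mapsto q^2\zeta$. As it tends to $1$, it equals $1$. This proves the
first formula in (\ref{sixf}) for $n=N/2$ and small $\zeta$.

Both sides are analytic in $\zeta\ne0$ away from the zeros of $\vartheta$. So
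the formula holds for all such $\zeta$, and by (\ref{shift}) for all $n$.
Setting $x_N=0$ gives the case of odd $N$.

We now restore the parameter. Let $\Delta_N(a;x)$ be the difference of the two
sides of the first formula. It is analytic in the stated polydisc. By
(\ref{s2}), (\ref{s3}) and the form of $G$,
\[
\Delta_{N+1}(a;x,0)=\Delta_N(a;x),\qquad \Delta_{N+1}(qa;x,a)=\Delta_N(a;x),
\]
and we have shown that $\Delta_N(0;x)=0$. Suppose that not all $\Delta_N$
vanish. Let $j\ge1$ be the least power of $a$ occurring in any of them, and let
$\delta_N(x)$ be its coefficient in $\Delta_N$. The two relations give
\[
\delta_N(x)=q^j\delta_{N+1}(x,0)=q^j\delta_N(x).
\]
Thus every $\delta_N$ is zero, a contradiction.

Finally,
\[
\vartheta(\zeta)F_\zeta(n-h)=\sum_sq^{s^2}\zeta^s\,\Prob(\chi\le n-h-s).
\]
Taking the constant term in $\zeta$ and using (\ref{avg}) gives the second
formula. \epf

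\section{Scaled limits}

\subsection{The exclusion process limit}

\begin{thm}\label{main}
Consider ASEP with the initial condition of the Introduction, for any
$p\in[0,1]$, and let $a$ be given by (\ref{ap}). For all $t\ge0$ and
$n,j\in\mathbb Z$, the formulas (\ref{m1}) and (\ref{m2}) hold. In addition, for
$\zeta>0$,
\begin{equation}\label{m4}
\Prob(\chi+\sigma-J_t\le n)=\tau_\zeta[z^{2n}G_t].
\end{equation}
\end{thm}

\pf The convergence of the six vertex model to ASEP is well known
\cite{BCG16,Ag17}; we give the argument for the present geometry. Take $N$ even
and large, and all $x_i$ equal to the positive solution $x$ of $b(x^2)=2t/N$.
Choose the parameter $a_N$ so that $\bar g(x)=p$. Then
\[
x=1-(1-q)t/N+O(N^{-2}),\qquad a_N\to a .
\]

The crossings can be arranged in layers $l=1,\dots,N-1$, where layer $l$ acts on
the bonds
\[
(l+1,l+2),\ (l+3,l+4),\ \dots,\ (2N-l-1,2N-l).
\]
Consider the Markov chain on $\mathbb Z$ in which even and odd bonds are updated
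alternately by $R(x^2)$. The above triangle contains every update which can
influence the flux through the bond $(N,N+1)$ in the first $N-1$ steps of this
chain. So $N/2-h$ has the law of that flux.

Realize each update by a right arrow with probability $2t/N$ or a left arrow
with probability $2qt/N$, and assign to layer $l$ the time $lt/N$. The arrows on
any finite set of bonds converge to independent Poisson processes of rates $1$
and $q$. Each bond is free of arrows with probability bounded below. Hence,
apart from an event whose probability is exponentially small in $M$, uniformly
in $N$, the flux is determined by the sites and bonds within distance $M$. It
follows that $N/2-h\to J_t$ in law.

On the circle $|z|=r$ we have, uniformly,
\[
z^NG(z)=\frac{(a_N/z;q)_\infty}{(a_Nz;q)_\infty}\Big(\frac{x-z}{1-xz}\Big)^N
\longrightarrow G_t(z).
\]
Replace $n$ by $n+N/2$ in (\ref{sixf}). Dominated convergence then gives
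(\ref{m4}) and (\ref{m1}). By Euler's summation,
\[
\sum_{l\ge0}d_ly^l=\frac{(qy;q)_\infty}{(q;q)_\infty}=\frac1{\mathbb E\,y^\chi}.
\]
Convolving (\ref{m1}) with the summable sequence $d_l$ therefore gives
(\ref{m2}). \epf

\subsection{The large time limit}

\begin{cor}\label{goe}
Fix $q$ and $p$. The estimates (\ref{m3}) hold as $t\to\infty$, uniformly for
$s$ in a bounded set.
\end{cor}

\pf Put $\delta=2T^{-1/3}$, $r=e^{-\delta}$ and $n=(-T+sT^{1/3})/4$. Parametrize
the circle by
\[
z=-e^{-\delta\xi},\qquad \xi=1+iy,\qquad |y|\le\pi/\delta .
\]
The measure $z^{2n}G_t\,d\mu$ on the circle becomes $f_\delta(y)\,dy/2\pi$,
where
\[
f_\delta(y)=\delta\,\eta(z)\frac{(a/z;q)_\infty}{(az;q)_\infty}\,
e^{E(\xi)-s\xi},\qquad
E(\xi)=T\Big(\frac{\delta\xi}2-\tanh\frac{\delta\xi}2\Big).
\]
In this form $\Lambda[z^{2n}G_t]$ extends to an entire function $\Phi(s)$. We
let $s$ range over a compact subset of $\mathbb C$, and take $|\zeta|=1$. Since
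\[
{\rm Re}\tanh\frac{\delta\xi}2=\frac{\sinh\delta}{\cosh\delta+\cos\delta y}
\ge\Big(1+\frac{1-\cos\delta y}{1+\cosh\delta}\Big)\tanh\frac\delta2
\]
and $T\delta^3=8$, we have ${\rm Re}\,E\le C-cy^2$ on the whole contour.

For a second point $z'$ with coordinate $\xi'=1+iy'$,
\[
S(z,z')=\frac{\sinh(\delta(\xi-\xi')/2)}{\sinh(\delta(\xi+\xi')/2)} .
\]
The ratio $K/S$ is analytic near $|z|=|z'|=1$ and equals $1$ at $z=z'=-1$. Put
\[
f_0(y)=-\frac{e^{\xi^3/3-s\xi}}{2\xi},\qquad S_0=\frac{\xi-\xi'}{\xi+\xi'},
\]
with $\xi'=0$ representing the atom. Then for some fixed $m$,
\begin{equation}\label{est}
|f_\delta-f_0|\le C\delta e^{-cy^2},\qquad
|S-S_0|+|K-S_0|\le C\delta(1+|y|)^m(1+|y'|)^m .
\end{equation}
When $|y|,|y'|\le1/\delta$ this follows from Taylor expansion, the bound on
${\rm Re}\,E$, and $|e^A-e^B|\le|A-B|\max(|e^A|,|e^B|)$. When a variable exceeds
$1/\delta$ in modulus, it follows because all factors other than the exponential
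are bounded by powers of $1/\delta$, and so by powers of that variable. Beyond
$|y|=\pi/\delta$ we set $f_\delta=0$ and $S=K=S_0$, which preserves (\ref{est}).

In the series (\ref{tau}), replace $f_\delta$ by
$f_0+\lambda(f_\delta-f_0)/\delta$, and interpolate $S$ and $K$ with $S_0$ in
the same way. By (\ref{est}) and Hadamard's inequality, the result is analytic
and uniformly bounded for $|\lambda|\le1$. Its values at $\lambda=\delta$ and
$\lambda=0$ thus differ by $O(\delta)$. By the identities of Schur and Cauchy,
the value at $\lambda=0$ is
\[
\sum_{k=0}^\infty\frac{(-1)^k}{k!}\int_{(1+i\mathbb R)^k}
\det\Big[\frac1{\xi_i+\xi_j}\Big]\prod_{i=1}^ke^{\xi_i^3/3-s\xi_i}
\frac{d\xi_i}{2\pi i}
=\det\big(1-{\rm Ai}(x+x'+s)\big)_{L^2(0,\infty)} .
\]
This determinant is $F_{\rm GOE}(s)$ \cite{Sa05,FS05}. From (\ref{avg}) we
conclude that $\Phi=F_{\rm GOE}+O(\delta)$ on compact subsets of $\mathbb C$. By
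Cauchy's estimate the same holds for the derivatives.

A unit step in $n$ changes $s$ by $2\delta$. Hence for $0\le l\le1/\delta$,
\begin{align*}
\Prob(\chi-J_t\le n-l)&=F_{\rm GOE}(s)+O((1+l)\delta),\\
\Prob(\chi-J_t=n-l)&=2\delta F_{\rm GOE}'(s)+O((1+l)\delta^2).
\end{align*}
Multiply by $d_l$ and sum over $l$. We have $\sum_ld_l=1$, and the terms with
$l>1/\delta$ contribute $O(e^{-c/\delta^2})$. With $j=-n$ this gives
(\ref{m3}). \epf

The second estimate in (\ref{m3}) shows that the rescaled distribution function
has jumps of order $T^{-1/3}$. It therefore cannot be approximated by a
continuous function to better than that order.

\section{Discussion}

\subsection{The totally asymmetric limit}
As $q\to0$ the shift $\chi$ disappears, and the two products over $i<j$ in
(\ref{Lam}) coincide. The Cauchy determinant then gives
\[
\Lambda[z^{2n}G]=\det\big(\delta_{ij}-\hat G_{-2n-2-i-j}\big)_{i,j\ge0},
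\]
where $\hat G_k$ are the Laurent coefficients of $G$. For the flat state $p=0$
this yields $\Prob(J_t\ge1)=1-e^{-t}$, as it must, and
\[
\Prob(J_t\ge2)=1-(1-2t+2t^2)e^{-t}-(1+2t+2t^2)e^{-2t}+e^{-3t}
=\frac{16\,t^6}{6!}+O(t^7).
\]
The leading term counts the $16$ orders in which the six necessary jumps can
occur.

For the six vertex model, the same determinant gives the probability that a
partition drawn from (\ref{br}) has at most $2n$ non-zero parts. This is seen by
combining the symplectic group average of \cite{BR01} with the Toeplitz plus
Hankel identity of \cite{BE09}. So at $q=0$ the height $h$ is distributed as the
number of non-zero odd labelled parts, and the model is a decimation of the
discrete form of (\ref{loe}).

\subsection{Superposition}
In \cite{FR04}, superimposing two orthogonal ensembles replaces Pfaffians by
determinants. There is a counterpart here. Let $Y$ and $Y'$ be independent
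copies of $\chi+\sigma-J_t$. The first assertion of Lemma \ref{wick} holds with
$\mu$ replaced by $z^{2n}G_t\,\mu$, by the same proof. Together with (\ref{m4})
it gives
\[
\Prob\big(\max(Y,Y')\le n\big)=\det(1-SK),
\]
a Fredholm determinant with scalar kernel on $(X,z^{2n}G_t\,\mu)$.

\subsection{The symmetric $q$-exponential}
The function in (\ref{oqr}) satisfies
\[
\exp_q(q^{1/2}z)-\exp_q(q^{-1/2}z)=(q^{1/2}-q^{-1/2})\,z\exp_q(z).
\]
Iterating this once shows that $n\mapsto\exp_q(zq^n)$ solves (\ref{rec}) with
$\zeta=(1-q)^2q^{-3/2}z^2$. Thus the generating function of \cite{OQR17} comes
from the same second order recurrence as ours, and Proposition \ref{fin} applies
to both. The difference lies in the choice of solution. Theirs is singled out by
being a power series in $z$. Ours is singled out by its decay as $n\to-\infty$,
which makes it a distribution function, and which was used in Proposition
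\ref{inv} to sum the series $\kappa_0$ and $\kappa_1$.

Our results concern the current through one bond at one time. Joint
distributions at several bonds remain open.

\begin{thebibliography}{99}\small
\bibitem{Ag17} A.~Aggarwal, Convergence of the stochastic six-vertex model to
the ASEP, Math. Phys. Anal. Geom. 20 (2017), 3.
\bibitem{ACH24} A.~Aggarwal, I.~Corwin and M.~Hegde, KPZ fixed point convergence
of the ASEP and stochastic six-vertex models, arXiv:2412.18117.
\bibitem{BR01} J.~Baik and E.M.~Rains, Algebraic aspects of increasing
subsequences, Duke Math. J. 109 (2001), 1--65.
\bibitem{BBCW18} G.~Barraquand, A.~Borodin, I.~Corwin and M.~Wheeler, Stochastic
six-vertex model in a half-quadrant and half-line open asymmetric simple
exclusion process, Duke Math. J. 167 (2018), 2457--2529.
\bibitem{BE09} E.L.~Basor and T.~Ehrhardt, Determinant computations for some
classes of Toeplitz--Hankel matrices, Oper. Matrices 3 (2009), 167--186.
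\bibitem{BBNV18} D.~Betea, J.~Bouttier, P.~Nejjar and M.~Vuleti\'c, The free
boundary Schur process and applications I, Ann. Henri Poincar\'e 19 (2018),
3663--3742.
\bibitem{BWZ15} D.~Betea, M.~Wheeler and P.~Zinn-Justin, Refined
Cauchy/Littlewood identities and six-vertex model partition functions: II,
J. Algebraic Combin. 42 (2015), 555--603.
\bibitem{Bo07} A.~Borodin, Periodic Schur process and cylindric partitions, Duke
Math. J. 140 (2007), 391--468.
\bibitem{BCG16} A.~Borodin, I.~Corwin and V.~Gorin, Stochastic six-vertex model,
Duke Math. J. 165 (2016), 563--624.
\bibitem{BFPS07} A.~Borodin, P.L.~Ferrari, M.~Pr\"ahofer and T.~Sasamoto,
Fluctuation properties of the TASEP with periodic initial configuration,
J. Stat. Phys. 129 (2007), 1055--1080.
\bibitem{CL11} P.~Calabrese and P.~Le Doussal, Exact solution for the
Kardar--Parisi--Zhang equation with flat initial conditions, Phys. Rev. Lett.
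106 (2011), 250603.
\bibitem{DM24} E.~Dimitrov and A.~Murthy, One-point asymptotics for half-flat
ASEP, Ann. Appl. Probab. 34 (2024).
\bibitem{FS05} P.L.~Ferrari and H.~Spohn, A determinantal formula for the GOE
Tracy--Widom distribution, J. Phys. A 38 (2005), L557--L561.
\bibitem{FR04} P.J.~Forrester and E.M.~Rains, Correlations for superpositions
and decimations of Laguerre and Jacobi orthogonal matrix ensembles with a
parameter, Probab. Theory Related Fields 130 (2004), 518--576.
\bibitem{GZ94} S.~Ghoshal and A.~Zamolodchikov, Boundary $S$ matrix and boundary
state in two-dimensional integrable quantum field theory, Internat. J. Modern
Phys. A 9 (1994), 3841--3885.
\bibitem{He24} J.~He, Boundary current fluctuations for the half-space ASEP and
six-vertex model, Proc. Lond. Math. Soc. 128 (2024).
\bibitem{IMS22} T.~Imamura, M.~Mucciconi and T.~Sasamoto, Solvable models in the
KPZ class: approach through periodic and free boundary Schur measures,
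arXiv:2204.08420.
\bibitem{Ku02} G.~Kuperberg, Symmetry classes of alternating-sign matrices under
one roof, Ann. of Math. 156 (2002), 835--866.
\bibitem{Le10} E.~Lee, Distribution of a particle's position in the ASEP with
the alternating initial condition, J. Stat. Phys. 140 (2010), 635--647.
\bibitem{Ok06} S.~Okada, An elliptic generalization of Schur's Pfaffian
identity, Adv. Math. 204 (2006), 530--538.
\bibitem{OQR17} J.~Ortmann, J.~Quastel and D.~Remenik, A Pfaffian representation
for flat ASEP, Comm. Pure Appl. Math. 70 (2017), 3--89; arXiv:1501.05626.
\bibitem{Po14} B.~Pozsgay, Overlaps between eigenstates of the XXZ spin-1/2
chain and a class of simple product states, J. Stat. Mech. (2014), P06011.
\bibitem{QS23} J.~Quastel and S.~Sarkar, Convergence of exclusion processes and
the KPZ equation to the KPZ fixed point, J. Amer. Math. Soc. 36 (2023),
251--289.
\bibitem{Ra00} E.M.~Rains, Correlation functions for symmetrized increasing
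subsequences, arXiv:math/0006097.
\bibitem{Sa05} T.~Sasamoto, Spatial correlations of the 1D KPZ surface on a flat
substrate, J. Phys. A 38 (2005), L549--L556.
\bibitem{Sk88} E.K.~Sklyanin, Boundary conditions for integrable quantum
systems, J. Phys. A 21 (1988), 2375--2389.
\bibitem{TW09} C.A.~Tracy and H.~Widom, Asymptotics in ASEP with step initial
condition, Comm. Math. Phys. 290 (2009), 129--154.
\end{thebibliography}

\end{document}
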